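\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ax}{Ax}
\newcommand{\define}[1]{\textbf{#1}}

\begin{document}

\title{\textbf{Commensurated free subgroups of hyperbolic groups}}
\author{Claude}
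\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which cocompact actions on locally finite trees lift to a hyperbolic group with hyperbolic vertex stabilizers: they are exactly the unimodular actions with finitely generated stabilizers. The lift can be chosen to be a $C'(1/6)$ group whose stabilizers are free of finite rank. It follows that a hyperbolic group can have a maximal subgroup of infinite index that is free of finite rank, and that $\PSL_2(\Q_p)$ is the Schlichting completion of a hyperbolic group along such a subgroup. We also construct hyperbolic groups with a finitely generated nonabelian free subgroup that is commensurated but contains no nontrivial normal subgroup.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Lambda$ be a group acting on a locally finite tree $T$. Throughout, actions on trees are simplicial, cocompact, and without inversions. Each vertex stabilizer is then \define{commensurated} in $\Lambda$, meaning that it meets each of its conjugates in a subgroup of finite index in both. Any surjection
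\[E\longrightarrow\Lambda\]
makes $E$ act on $T$, and we say that $E$ \define{lifts} the action of $\Lambda$. We study the following problem.

\begin{quote}
\emph{Which actions on locally finite trees lift to a hyperbolic group in such a way that the vertex stabilizers are also hyperbolic? Can such a group act faithfully, with infinite stabilizers?}
\end{quote}

If a hyperbolic group has an infinite hyperbolic commensurated subgroup of infinite index, then the isomorphism type of the subgroup is severely restricted, by a theorem of Lazarovich, Margolis and Mj \cite{LMM}. The problem above concerns the other half of the picture, namely the way the ambient group permutes the cosets. We show that for trees the only constraints are the obvious ones.

\subsection{Statements of results}

An action on a locally finite tree is \define{unimodular} if the closure of its image in the automorphism group of the tree is unimodular. A combinatorial form of this condition is recalled in Section~\ref{sec:unimod}. By a \define{$C'(1/6)$ group} we mean a group with a finite $C'(1/6)$ presentation in which no relator is a proper power. Such groups are torsion-free and hyperbolic. They are also virtually special, and so embed in $\GL_N(\Z)$ for some $N$ \cite{Wise,Agol,HW}.

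\begin{theorem}\label{thm:main}
For an action of a group $\Lambda$ on a locally finite tree, the following are equivalent.
\begin{enumerate}
\item[(1)] The action is unimodular and its vertex stabilizers are finitely generated.
\item[(2)] The action lifts to a hyperbolic group whose vertex stabilizers are hyperbolic.
\item[(3)] The action lifts to a $C'(1/6)$ group whose vertex stabilizers are nonabelian free groups of finite rank.
\end{enumerate}
\end{theorem}

The lifts that we build have a large kernel, which is a normal subgroup lying inside every stabilizer. One might suspect that an infinite, finitely generated, commensurated subgroup of a hyperbolic group always contains a nontrivial normal subgroup. Our second theorem shows that it need not.

\begin{theorem}\label{thm:faithful}
Suppose that the action of $\Lambda$ on $T$ satisfies the conditions of Theorem~\ref{thm:main}. Then there is a $C'(1/6)$ group $E^*$ acting on an infinite, locally finite tree $T^*\supset T$ such that
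\begin{itemize}
\item[(i)] the action is faithful,
\item[(ii)] the vertex stabilizers are nonabelian free groups of finite rank, and
\item[(iii)] some subgroup $E\le E^*$ preserves $T$, and its action on $T$ lifts that of $\Lambda$.
\end{itemize}
In particular, there is a hyperbolic group with a finitely generated, nonabelian, free, commensurated subgroup that contains no nontrivial normal subgroup of the ambient group.
\end{theorem}

The \define{Schlichting completion} of a group $E$ along a commensurated subgroup $F$ is the closure of the image of $E$ in $\mathrm{Sym}(E/F)$. It is a totally disconnected, locally compact group that stands in for the quotient $E/F$; see \cite{SW}. Corollary~\ref{cor:completion} restates Theorem~\ref{thm:main} in this language. Here is one instance.

\begin{corollary}\label{cor:maximal}
For each prime $p$ there is a $C'(1/6)$ group $E$ with a commensurated subgroup $F$, free of finite rank, such that
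\begin{itemize}
\item[(i)] the Schlichting completion of $E$ along $F$ is the simple group $\PSL_2(\Q_p)$, and
\item[(ii)] $F$ is a maximal subgroup of $E$ and has infinite index.
\end{itemize}
\end{corollary}

\begin{remark}
We do not obtain maximality and faithfulness in the same example. The subgroup in Corollary~\ref{cor:maximal} has nontrivial normal core, and those constructed for Theorem~\ref{thm:faithful} are not maximal. Our results also say nothing about completions that do not act properly on a tree.
\end{remark}

\subsection{Motivation from normal subgroups and earlier work}

The first examples of hyperbolic commensurated subgroups were normal. Bestvina, Feighn and Handel \cite{BFH} constructed hyperbolic free-by-free groups, and Mosher \cite{Mosher} constructed hyperbolic surface-by-free groups. These lift the action of a free group on its Cayley tree.

Min \cite{Min} went beyond normal subgroups. She reglued graphs of surface groups, with edge groups of finite index, by pseudo-Anosov maps, and obtained a hyperbolic group that is not commensurable with any surface-by-free group. Ghosh and Mj \cite{GM} developed the analogous regluing for graphs of free groups. These two papers are the closest predecessors of ours, and the idea of producing hyperbolicity by regluing comes from them. They use the flaring criterion of Bestvina and Feighn \cite{BF}, and they do not prescribe the resulting group of tree automorphisms. As far as we know, the existence of an example with trivial normal core had not been established.

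The general restriction on the subgroup is the following.

\begin{theorem}[Lazarovich--Margolis--Mj \cite{LMM}]\label{thm:LMM}
A non-elementary hyperbolic commensurated subgroup of infinite index in a hyperbolic group is virtually a free product of hyperbolic surface groups and free groups.
\end{theorem}

If one only wants finitely generated stabilizers, then an action of a finitely presented group can be lifted by the Rips construction \cite{Rips}. That construction gives no control on the isomorphism type of the stabilizers, which in general are not finitely presented. Theorem~\ref{thm:main} is a version of it in which they are free.

Corollary~\ref{cor:maximal} bears on a question going back to Margulis and Soifer \cite{MS}: when can a maximal subgroup of infinite index be finitely generated? Non-elementary torsion-free hyperbolic groups always have maximal subgroups of infinite index \cite{GG}, but in lattices in $\PSL_2(\C)$ these are never finitely generated \cite{GSS}. The Rips construction does give finitely generated examples in hyperbolic groups. The point of Corollary~\ref{cor:maximal} is that the subgroup is free of finite rank.

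\subsection{Outline of proof}

The main tool is Theorem~\ref{thm:reglue}. It says that a graph of free groups can be reglued so that its fundamental group becomes a $C'(1/6)$ group, using only automorphisms that are trivial modulo prescribed normal subgroups of the edge groups. We split a basis of each edge group into two parts and multiply the letters of either part by words in the other. In a suitable presentation, each of these words appears in exactly one relator. The words can therefore be chosen independently, and the choice is made in Section~\ref{sec:cosets}.

In Section~\ref{sec:lift} we use unimodularity to lift the given action to some graph of free groups. Regluing modulo the kernel of the lift then proves Theorem~\ref{thm:main}.

For Theorem~\ref{thm:faithful}, we arrange that the kernel of the action is killed by one representation of a vertex group in $\PSL_2(\C)$ and is invariant under certain perturbed Nielsen moves. Section~\ref{sec:faithful} shows that, whatever the perturbations are, the orbit of this representation is Zariski dense. The kernel is then killed by every representation.

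\section{Preliminaries}

\subsection{Graphs of groups}

We follow Serre \cite{Serre}. Let $Y$ be a finite connected graph. An oriented edge $e$ has an origin $o(e)$ and a reverse $\bar e$. A graph of groups $\cF$ over $Y$ consists of groups $F_v$ and $F_e=F_{\bar e}$, together with injections $\iota_e\colon F_e\to F_{o(e)}$.

We use the presentation of $\pi_1(\cF)$ that comes from the barycentric subdivision of $Y$. The subdivision has one unoriented edge for each oriented edge $e$ of $Y$, joining the midpoint of $e$ to $o(e)$. Choose a maximal tree in the subdivision. Put $t_e=1$ for the edges of this tree, and let $t_e$ be a new letter otherwise. Let $\Phi$ be the free product of the vertex groups, the edge groups (one for each pair $\{e,\bar e\}$), and the free group on the new letters. Then $\pi_1(\cF)$ is the quotient of $\Phi$ by the relations
\begin{equation}\label{eq:presentation}
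t_e^{-1}\,x\,t_e=\iota_e(x),
\end{equation}
where $e$ runs over the oriented edges and $x$ runs over any generating set of $F_e$. The generating sets used for $e$ and $\bar e$ may differ.

Let $\cL$ be a second graph of groups over $Y$, with groups $\Lambda_v,\Lambda_e$ and injections $\jmath_e$. We say that $\cF$ \define{lies over} $\cL$ if we are given surjections $\pi_v\colon F_v\to\Lambda_v$ and $\pi_e=\pi_{\bar e}\colon F_e\to\Lambda_e$ such that, for all $e$,
\begin{equation}\label{eq:over}
\pi_{o(e)}\circ\iota_e=\jmath_e\circ\pi_e
\qquad\text{and}\qquad
\iota_e(F_e)=\pi_{o(e)}^{-1}\big(\jmath_e(\Lambda_e)\big).
\end{equation}

\begin{lemma}\label{lem:over}
If $\cF$ lies over $\cL$, then $\pi_1(\cF)$ lifts the action of $\pi_1(\cL)$ on its Bass--Serre tree, and the vertex stabilizers of the lift are the conjugates of the groups $F_v$.
\end{lemma}

\begin{proof}
By \eqref{eq:presentation} and the first equation in \eqref{eq:over}, the maps $\pi_v$ and $\pi_e$ induce a surjection $\pi_1(\cF)\to\pi_1(\cL)$ and an equivariant map of Bass--Serre trees. The second equation says that each map $F_{o(e)}/\iota_e(F_e)\to\Lambda_{o(e)}/\jmath_e(\Lambda_e)$ is bijective. So the map of trees is bijective on the star of every vertex, and is therefore an isomorphism.
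\end{proof}

\subsection{Unimodularity}\label{sec:unimod}

Let $\cL$ be the quotient graph of groups of an action on a locally finite tree, and write $i(e)=[\Lambda_{o(e)}:\jmath_e(\Lambda_e)]$. The action is unimodular if and only if there are positive rational numbers $m_v$ with
\begin{equation}\label{eq:unimod}
i(e)\,m_{o(e)}=i(\bar e)\,m_{o(\bar e)}\qquad\text{for all }e;
\end{equation}
see \cite{BK}. After scaling we may take the $m_v$ to be integers. The graph $Y$ and the indices $i(e)$ do not change when the action is lifted.

\subsection{Small cancellation}

Fix a free group $\Phi$ with a finite basis, acting on its Cayley tree. A nontrivial element $g$ has an axis $\Ax(g)$ and a translation length $\|g\|$. The stabilizer of $\Ax(g)$ is the centralizer of $g$. If $g$ and $h$ have different axes, these overlap in length at most $\|g\|+\|h\|$.

We verify small cancellation in the following form. Let $r_1,\dots,r_s\in\Phi$ be nontrivial, and suppose that for all $j,k$ and all $g\in\Phi$,
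\begin{equation}\label{eq:sc}
\mathrm{length}\big(\Ax(r_j)\cap g\Ax(r_k)\big)<\tfrac16\|r_j\|
\quad\text{unless $j=k$ and $g\in\langle r_j\rangle$.}
\end{equation}
A piece of the cyclically reduced relators gives a nonexceptional overlap of at least the same length. A proper root of $r_j$ would preserve $\Ax(r_j)$ without lying in $\langle r_j\rangle$. Hence \eqref{eq:sc} implies that $\Phi/\langle\!\langle r_1,\dots,r_s\rangle\!\rangle$ is a $C'(1/6)$ group.

\section{Small cancellation in prescribed cosets}\label{sec:cosets}

The next lemma adapts the words used by Rips \cite{Rips} to arbitrary cosets of nonabelian subgroups. The subgroups may overlap or coincide.

\begin{lemma}\label{lem:cosets}
Let $H_1,\dots,H_s$ be nonabelian subgroups of $\Phi$, and let $c_1,\dots,c_s\in\Phi$. Then there are elements $r_j\in H_jc_j$ satisfying \eqref{eq:sc}.
\end{lemma}

\begin{proof}
Choose noncommuting elements $u_j,v_j\in H_j$. At least one of $c_j$ and $v_jc_j$ fails to commute with $u_j$; call it $d_j$. Put $m=31$ and $M=sm$, and choose pairwise distinct integers $M_{j,i}\in[M,2M]$ for $1\le j\le s$ and $1\le i\le m$. For a large common multiple $N$ of the numbers $\|u_j\|$, set $n_{j,i}=NM_{j,i}/\|u_j\|$ and
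\[r_j=u_j^{n_{j,1}}\,v_j\,u_j^{n_{j,2}}\,v_j\cdots v_j\,u_j^{n_{j,m}}\,d_j\ \in\ H_jc_j.\]
We extend $M_{j,i}$ and $n_{j,i}$ periodically to all $i\in\Z$. Below, $O(1)$ denotes a quantity bounded independently of $N$.

Let $\cA$ be the set of all translates of the lines $\Ax(u_1),\dots,\Ax(u_s)$. Distinct members of $\cA$ overlap in length at most $D=2\max_j\|u_j\|$.

We first describe the axis of $r_j$. Choose $x_j\in\Ax(u_j)$. For $1\le i\le m$, let $g_{j,i}$ be the part of the above product that precedes $u_j^{n_{j,i}}$, and extend to all $i$ by $g_{j,i+m}=r_jg_{j,i}$. The segment
\[\tau_{j,i}=\big[\,g_{j,i}\,x_j,\ g_{j,i}\,u_j^{n_{j,i}}x_j\,\big]\]
has length $NM_{j,i}$ and lies on the line $A_{j,i}=g_{j,i}\Ax(u_j)\in\cA$. Its terminal point is at distance $O(1)$ from the initial point of $\tau_{j,i+1}$. Since neither $v_j$ nor $d_j$ commutes with $u_j$, we have $A_{j,i}\ne A_{j,i+1}$. Thus consecutive segments overlap in length at most $D$.

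Join consecutive segments by geodesic arcs and tighten the resulting path. At each junction only $O(1)$ is cancelled. So for large $N$ we obtain a line $L_j$ along which $r_j$ translates, and
\begin{equation}\label{eq:length}
L_j=\Ax(r_j),\qquad \|r_j\|\ge mMN-O(1).
\end{equation}
Put $\sigma_{j,i}=L_j\cap A_{j,i}$. This segment contains all but $O(1)$ of $\tau_{j,i}$. It extends only $O(1)$ further, since it cannot run along $\tau_{j,i\pm1}$ for more than $D$. Hence
\begin{equation}\label{eq:blocks}
\mathrm{length}(\sigma_{j,i})=NM_{j,i}+O(1),\qquad \sigma_{j,i+m}=r_j\,\sigma_{j,i},
\end{equation}
and these segments occur in order along $L_j$, with gaps and overlaps of length $O(1)$. For large $N$ it follows that
\begin{itemize}
\item[$(*)$] a line of $\cA$ that meets $L_j$ in length at least $N/2$ is one of the $A_{j,i}$.
\end{itemize}
Indeed, such a line overlaps some $\sigma_{j,i}$ in length greater than $D$.

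Now suppose that $L_j\cap gL_k$ has length at least $5MN$. By \eqref{eq:blocks}, it contains some $\sigma_{j,i}$ in its interior. The lines $L_j$ and $gL_k$ agree near $\sigma_{j,i}$, so $A_{j,i}\cap gL_k=\sigma_{j,i}$. Applying $(*)$ to $L_k$ gives $A_{j,i}=gA_{k,i'}$ for some $i'$, and therefore $\sigma_{j,i}=g\,\sigma_{k,i'}$. Comparing lengths gives $M_{j,i}=M_{k,i'}$ once $N$ is large. Thus $j=k$ and $i'=i+lm$ for some $l\in\Z$. The element $gr_j^{\,l}$ preserves the finite segment $\sigma_{j,i}$, so it is trivial, and $g\in\langle r_j\rangle$.

Finally, $5MN<\|r_j\|/6$ for large $N$, by \eqref{eq:length} and the choice $m=31$. This proves \eqref{eq:sc}.
\end{proof}

\section{Regluing modulo a normal subgroup}\label{sec:reglue}

Let $K$ be a normal subgroup of a finitely generated free group $F$. An automorphism $\psi$ of $F$ is \define{trivial modulo $K$} if $\psi(x)K=xK$ for all $x\in F$. Such automorphisms form a group. We call $K$ \define{wide} if it contains four elements of some basis of $F$.

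Given a graph of groups $\cF$ and automorphisms $\psi_e\in\Aut(F_e)$, one for each oriented edge, the \define{regluing} of $\cF$ is obtained by replacing each $\iota_e$ with $\iota_e\circ\psi_e$.

\begin{theorem}\label{thm:reglue}
Let $\cF$ be a finite graph of finitely generated free groups. For each edge, let $K_e=K_{\bar e}$ be a wide normal subgroup of $F_e$. Then there are automorphisms $\psi_e$, trivial modulo $K_e$, such that the fundamental group of the regluing is a $C'(1/6)$ group.
\end{theorem}

\begin{proof}
For each oriented edge $e$, choose a basis $A_e\sqcup B_e$ of $F_e$ such that each of $A_e$ and $B_e$ contains two elements of $K_e$. The groups $K_e\cap\langle A_e\rangle$ and $K_e\cap\langle B_e\rangle$ are then nonabelian. Given any elements
\[z_{e,a}\in K_e\cap\langle B_e\rangle\quad(a\in A_e),\qquad y_{e,b}\in K_e\cap\langle A_e\rangle\quad(b\in B_e),\]
define automorphisms of $F_e$ by
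\[\alpha_e\colon\ a\mapsto z_{e,a}\,a,\quad b\mapsto b,
\qquad\qquad
\beta_e\colon\ a\mapsto a,\quad b\mapsto y_{e,b}\,b.\]
Both are trivial modulo $K_e$, and so is $\psi_e=\alpha_e\circ\beta_e^{-1}$.

Write the relations \eqref{eq:presentation} for the regluing using the generating set $\beta_e(A_e\sqcup B_e)$ of $F_e$. They read
\[t_e^{-1}\,\beta_e(x)\,t_e=\iota_e\big(\alpha_e(x)\big),\qquad x\in A_e\sqcup B_e.\]
So the fundamental group is the quotient of the finitely generated free group $\Phi$ by the relators
\begin{align*}
&\iota_e(z_{e,a})\cdot\big(\iota_e(a)\,t_e^{-1}a^{-1}t_e\big) &&(a\in A_e),\\
&y_{e,b}\cdot\big(b\,t_e\,\iota_e(b)^{-1}t_e^{-1}\big) &&(b\in B_e).
\end{align*}
Neither $\Phi$ nor the factors in parentheses depend on our choices. The first factors range independently over the nonabelian subgroups $\iota_e(K_e\cap\langle B_e\rangle)$ and $K_e\cap\langle A_e\rangle$ of $\Phi$. By Lemma~\ref{lem:cosets}, they can be chosen so that the relators satisfy \eqref{eq:sc}.
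\end{proof}

\begin{remark}
Suppose that $\cF$ lies over $\cL$ and that each $\psi_e$ is trivial modulo $\ker\pi_e$. Then $\pi_e\circ\psi_e=\pi_e$, and the image of $\iota_e$ is unchanged. Hence the regluing also lies over $\cL$, by the same maps.
\end{remark}

\section{Unimodularity implies a free lift}\label{sec:lift}

We need the standard fact that sufficiently redundant generating tuples are Nielsen equivalent.

\begin{lemma}\label{lem:nielsen}
Let $C$ and $C'$ be free groups of the same rank $n\ge2k$, and let $q\colon C\to Q$ and $q'\colon C'\to Q$ be surjections. Suppose that each of them kills all but at most $k$ elements of some basis. Then there is an isomorphism $\theta\colon C\to C'$ with $q'\circ\theta=q$.
\end{lemma}

\begin{proof}
Identify $C$ and $C'$ with the free group on $x_1,\dots,x_n$ so that $q'(x_i)=1$ for $i>k$ and $q(x_i)=1$ for $i\le k$. For $i>k$, choose $w_i\in\langle x_1,\dots,x_k\rangle$ with $q'(w_i)=q(x_i)$. Let $\theta_1$ send $x_i$ to $w_ix_i$ for $i>k$ and fix the other letters.

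Then $q'\theta_1$ agrees with $q$ on $\langle x_{k+1},\dots,x_n\rangle$, and so maps this subgroup onto $Q$. For $i\le k$, choose $w_i$ in this subgroup with $q'\theta_1(w_ix_i)=1$. Let $\theta_2$ send $x_i$ to $w_ix_i$ for $i\le k$ and fix the other letters. Take $\theta=\theta_1\theta_2$.
\end{proof}

\begin{proposition}\label{prop:model}
Let $\cL$ be a finite graph of groups whose indices $i(e)$ are finite and satisfy \eqref{eq:unimod}. For each vertex, fix a finite generating tuple $S_v$ of $\Lambda_v$, with repetitions allowed. Then there is a graph $\cF$ of finitely generated free groups lying over $\cL$ such that
\begin{itemize}
\item[(a)] each $\ker\pi_e$ is wide, and
\item[(b)] each $F_v$ has a basis consisting of a lift of each entry of $S_v$ and at least eight further elements, all lying in $\ker\pi_v$.
\end{itemize}
\end{proposition}

\begin{proof}
After padding with identity elements, we may assume that all the tuples have the same length $d\ge1$. Let $k$ be an upper bound for the numbers $d\cdot i(e)$, and put $M=2k+d+8$. Take positive integers $m_v$ as in \eqref{eq:unimod}. Let $F_v$ be free of rank $1+Mm_v$. Define $\pi_v$ by sending the first $d$ basis elements to $S_v$ and the rest to $1$. Then (b) holds.

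For an edge $e$ with origin $v$, let $C_e=\pi_v^{-1}(\jmath_e\Lambda_e)$ and let $q_e=\jmath_e^{-1}\circ\pi_v\colon C_e\to\Lambda_e$. The group $C_e$ has index $i(e)$ in $F_v$, so its rank is
\[n_e=1+M\,m_v\,i(e)\ \ge\ 2k+8.\]
By \eqref{eq:unimod}, $n_e=n_{\bar e}$.

Consider the cover of the rose for $F_v$ that corresponds to $C_e$. The part lying over the first $d$ petals is connected, because $S_v$ generates $\Lambda_v$. Every other petal lifts to a loop at each vertex, because $C_e$ contains $\ker\pi_v$. A maximal tree in the first part therefore gives a basis of $C_e$ in which all but at most $d\cdot i(e)\le k$ elements lie in $\ker q_e$. In particular, $\ker q_e$ is wide.

Choose one edge $e$ from each pair $\{e,\bar e\}$. Lemma~\ref{lem:nielsen} gives an isomorphism $\theta_e\colon C_e\to C_{\bar e}$ with $q_{\bar e}\circ\theta_e=q_e$. Put $F_e=C_e$ and $\pi_e=q_e$. Let $\iota_e$ be the inclusion, and let $\iota_{\bar e}=\theta_e$. Then \eqref{eq:over} and (a) hold.
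\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume (1), and let $\cL$ be the quotient graph of groups. Take $\cF$ from Proposition~\ref{prop:model} and apply Theorem~\ref{thm:reglue} with $K_e=\ker\pi_e$. The regluing lies over $\cL$, and its fundamental group is a $C'(1/6)$ group. Lemma~\ref{lem:over} now gives (3). Clearly (3) implies (2).

Assume (2), and let $E$ be the lift, with vertex groups $E_v$ and edge groups $E_e$. The stabilizers in $\Lambda$ are quotients of the $E_v$, so they are finitely generated. It remains to solve \eqref{eq:unimod}. If the tree is finite, then $Y$ is a tree and the equations can be solved one edge at a time.

Otherwise the $E_v$ are pairwise commensurable, commensurated subgroups of infinite index. If they are finite, take $m_v=1/|E_v|$. They are not two-ended, since the commensurator of a two-ended subgroup of a hyperbolic group contains it with finite index. In the remaining case, Theorem~\ref{thm:LMM} shows that each $E_v$ has a negative rational Euler characteristic. Since $\chi(E_e)=i(e)\,\chi(E_{o(e)})$ for each $e$, we may take $m_v=-\chi(E_v)$.
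\end{proof}

\section{Dense orbits imply faithfulness}\label{sec:faithful}

Let $G=\PSL_2(\C)$, which is a connected affine algebraic group. For a free group $F$ of rank $n$, the set $X=\Hom(F,G)=G^n$ is a smooth irreducible variety. The group $\Aut(F)$ acts on it by precomposition, through automorphisms of the variety. The idea of separating the elements of a group by precomposing one homomorphism with many twists goes back to Baumslag \cite{Baumslag}. We need a version that survives the perturbations made in Theorem~\ref{thm:reglue}.

\begin{lemma}\label{lem:transversal}
Let $W\subset X$ be a smooth irreducible subvariety, and let $Z\subset X$ be Zariski closed. Suppose that for each $w$ in a Zariski dense subset of $W$ there is a complex submanifold $V_w\subset Z$ through $w$ with $T_wX=T_wW\oplus T_wV_w$. Then $Z=X$.
\end{lemma}

\begin{proof}
If not, there is a nonzero regular function $f$ that vanishes on $Z$. Since $X$ is irreducible, $f$ has a finite order of vanishing at every point. Let $k$ be the least order attained on $W$. The points where the order exceeds $k$ form a Zariski closed set, cut out by the left-invariant derivatives of $f$ of order at most $k$. So the order is exactly $k$ at some point $w$ of the given dense subset.

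Choose holomorphic coordinates $(a,b)$ centered at $w$ in which $W=\{b=0\}$ and $V_w=\{a=0\}$. As $f$ has order at least $k$ at every point of $W$, each monomial in its Taylor series has degree at least $k$ in $b$. The part of total degree $k$ is thus a nonzero polynomial in $b$ alone. Hence $f$ does not vanish on $V_w$, a contradiction.
\end{proof}

Now suppose that $F$ has a basis $P\sqcup R$, and that $\rho_0\colon F\to G$ maps each of $\langle P\rangle$ and $\langle R\rangle$ onto $\PSL_2(\Z)$. For a basis letter $y$, let $K(y)$ be the normal closure in $F$ of those letters that lie in $\ker\rho_0$ and belong to the same part, $P$ or $R$, as $y$. For letters $x$ and $y$ in different parts, let $\nu_{x,y}$ be the Nielsen automorphism that sends $x$ to $yx$ and fixes the other letters.

\begin{proposition}\label{prop:dense}
For each such pair $(x,y)$, let $\psi_{x,y}$ be any automorphism that is trivial modulo $K(y)$. Let $\Gamma\le\Aut(F)$ be generated by the automorphisms $\gamma_{x,y}=\nu_{x,y}\circ\psi_{x,y}$. Then
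\[\bigcap_{\gamma\in\Gamma}\ker(\rho_0\circ\gamma)=1.\]
\end{proposition}

\begin{proof}
Write $X=G^P\times G^R$. Let $Z$ be the Zariski closure of the $\Gamma$-orbit of $\rho_0$; it is $\Gamma$-invariant. Consider the subvarieties
\[W_P=\{\rho_0|_P\}\times G^R\qquad\text{and}\qquad W_R=G^P\times\{\rho_0|_R\},\]
whose tangent spaces at $\rho_0$ are complementary.

Let $y\in P$, $x\in R$ and $\rho\in W_P$. Then $\rho\circ\nu_{x,y}$ lies in $W_P$, so it kills $K(y)$. Therefore $\rho\circ\gamma_{x,y}=\rho\circ\nu_{x,y}$. In other words, $\gamma_{x,y}$ preserves $W_P$ and acts on it by multiplying the $x$-coordinate on the left by $\rho_0(y)$.

The orbit of $\rho_0$ under the group generated by these elements is thus $\{\rho_0|_P\}\times\PSL_2(\Z)^R$, which is Zariski dense in $W_P$. So $W_P\subset Z$. By symmetry, the group $\Gamma_R$ generated by the $\gamma_{x,y}$ with $y\in R$ preserves $W_R$, and the $\Gamma_R$-orbit of $\rho_0$ is Zariski dense in $W_R$.

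For $\gamma\in\Gamma_R$, the submanifold $W_P\circ\gamma$ lies in $Z$ and passes through $\rho_0\circ\gamma$. Its tangent space there is complementary to that of $W_R\circ\gamma=W_R$. Lemma~\ref{lem:transversal} gives $Z=X$.

An element of $F$ that lies in every $\ker(\rho_0\circ\gamma)$ is therefore killed by every homomorphism $F\to G$. Some such homomorphism is injective, so the element is trivial.
\end{proof}

We also use Ihara's theorem \cite[Chapter II, \S1.4]{Serre}. For a prime $p$, the group $\Delta=\PSL_2(\Z[1/p])$ acts faithfully on the $(p+1)$-regular tree with quotient a single edge. Thus
\begin{equation}\label{eq:ihara}
\Delta=\Delta_0*_{\Delta_{01}}\Delta_1,\qquad \Delta_0=\PSL_2(\Z)\cong\Delta_1,
\end{equation}
where $\Delta_{01}$ has index $p+1$ in both factors. A normal subgroup of $\Delta$ contained in $\Delta_0$ fixes every vertex of one type. It then fixes the whole tree, and so is trivial.

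\begin{proof}[Proof of Theorem~\ref{thm:faithful}]
Let $\cL$ be the quotient graph of groups for $\Lambda$, over the graph $Y$, and fix a vertex $v$ of $Y$. Replace every vertex and edge group of $\cL$ by its direct product with $\Delta_0$. Then attach a new edge $\varepsilon$ from $v$ to a new vertex $w$, with edge group $\Lambda_v\times\Delta_{01}$ and vertex group $\Lambda_v\times\Delta_1$ at $w$. The resulting graph of groups $\cL'$ satisfies \eqref{eq:unimod} with $m_w=m_v$. Its part over $Y$ has fundamental group $\Lambda\times\Delta_0$ and Bass--Serre tree $T$. Its part over $\varepsilon$ has fundamental group $\Lambda_v\times\Delta$.

Apply Proposition~\ref{prop:model} to $\cL'$, taking $S_v$ to be a generating set of $\Lambda_v\times\Delta_0$ listed twice. Write $F=F_v$, and let $\rho_0\colon F\to\Delta_0\le G$ be the second coordinate of $\pi_v$. By part (b) of the proposition, $F$ has a basis $P\sqcup R$ in which each part maps onto a generating set of $\Delta_0$ and contains at least four letters of $\ker\rho_0$. So the notation of Proposition~\ref{prop:dense} applies, and every $K(y)$ is wide.

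For each pair $(x,y)$ of letters in different parts, attach a loop $f$ at $v$ with
\[F_f=F,\qquad \iota_f=\nu_{x,y},\qquad \iota_{\bar f}=\mathrm{id},\qquad K_f=K(y).\]
On the other edges put $K_e=\ker\pi_e$. Reglue this enlarged graph of free groups by Theorem~\ref{thm:reglue}. Let $E^*$ be its fundamental group and $T^*$ its Bass--Serre tree.

Then $E^*$ is a $C'(1/6)$ group, $T^*$ is infinite and locally finite, and (ii) holds. Away from the new loops, the regluing still lies over $\cL'$. By Lemma~\ref{lem:over}, the fundamental group $E$ of the part over $Y$ satisfies (iii).

It remains to prove (i). Let $N$ be a normal subgroup of $E^*$ contained in $F$. The fundamental group of the part over $\varepsilon$ is a subgroup of $E^*$ that surjects onto $\Delta$ by a homomorphism extending $\rho_0$. So $\rho_0(N)$ is a normal subgroup of $\Delta$ contained in $\Delta_0$, and hence $\rho_0(N)=1$.

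For the loop $f$ associated to $(x,y)$, the relations \eqref{eq:presentation} show that $t_{\bar f}^{-1}t_f$ normalizes $F$ and induces the automorphism
\[\gamma_{x,y}=\nu_{x,y}\circ\big(\psi_f\circ\psi_{\bar f}^{-1}\big).\]
The factor in parentheses is trivial modulo $K(y)$. As $N$ is normal in $E^*$, it is invariant under the group $\Gamma$ generated by these automorphisms. Thus $N\le\ker(\rho_0\circ\gamma)$ for every $\gamma\in\Gamma$, and Proposition~\ref{prop:dense} gives $N=1$. This applies in particular to the kernel of the action on $T^*$.
\end{proof}

\section{Applications}

We first restate Theorem~\ref{thm:main} in terms of completions.

\begin{corollary}\label{cor:completion}
Let $\Lambda_0$ be a finitely generated commensurated subgroup of a group $\Lambda$. Suppose that the Schlichting completion $\mathcal G$ of $\Lambda$ along $\Lambda_0$ is unimodular and acts continuously, properly and cocompactly on a locally finite tree. Then some $C'(1/6)$ group $E$ surjects onto $\Lambda$ so that the preimage $F$ of $\Lambda_0$ is free of finite rank. The Schlichting completion of $E$ along $F$ is $\mathcal G$.
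\end{corollary}

\begin{proof}
Subdivide the tree to remove inversions. The closure of the image of $\Lambda_0$ in $\mathcal G$ is compact and open, and its preimage in $\Lambda$ is $\Lambda_0$. This closure fixes a vertex $x$ and has finite index in $\mathcal G_x$. Hence $\Lambda_0$ has finite index in $\Lambda_x$, and all vertex stabilizers in $\Lambda$ are finitely generated.

Since $\Lambda$ has dense image and the stabilizers in $\mathcal G$ are open, the two groups have the same quotient graph and the same indices. If $\mu$ is a Haar measure on $\mathcal G$, then the numbers $m_v=\mu(\mathcal G_x)/\mu(\mathcal G_v)$ are rational and solve \eqref{eq:unimod}.

Let $E$ be the lift given by Theorem~\ref{thm:main}(3). Then $F$ has finite index in the free group $E_x$. Finally, $E/F=\Lambda/\Lambda_0$, and $E$ and $\Lambda$ induce the same permutation group on this set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:maximal}]
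The Schlichting completion of $\Delta$ along $\Delta_0$ is $\PSL_2(\Q_p)$, which acts on the tree of \eqref{eq:ihara}. Corollary~\ref{cor:completion} gives $E$ and $F$ satisfying (i). For (ii) it suffices to recall why the infinite-index subgroup $\Delta_0$ is maximal in $\Delta$.

Let $x$ be the vertex fixed by $\Delta_0$. The sphere of radius $k$ about $x$ is the projective line over $\Z/p^k\Z$, on which $\SL_2(\Z)$ acts transitively. Suppose that $\Delta_0<H\le\Delta$, with the first inclusion proper. The orbit $Hx$ contains a vertex $y\ne x$, and hence the whole sphere about $x$ through $y$. As the tree has valence at least three, this sphere contains a vertex at distance two from $y$.

Since $H$ contains the stabilizer of $y$, the orbit contains every vertex at distance two from $y$. The same then holds at each point of the orbit. So $Hx$ consists of all vertices of the same type as $x$, and $H=\Delta$.
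\end{proof}

A maximal subgroup of infinite index lies in no proper subgroup of finite index. Thus the free subgroup $F$ in Corollary~\ref{cor:maximal} surjects onto every finite quotient of $E$, although $E$ is virtually special and all its quasiconvex subgroups are separable \cite{HW}.

\begin{example}
Burger and Mozes \cite{BM} constructed infinite simple groups that are amalgams of two finitely generated free groups over a subgroup of finite index in both. The quotient graph is a single edge, so \eqref{eq:unimod} can be solved. By Theorem~\ref{thm:main}, each of these simple groups is the image of a $C'(1/6)$ group in which the preimages of the two factors are free of finite rank.

By contrast, the action of the Baumslag--Solitar group $\langle a,t\mid ta^2t^{-1}=a^3\rangle$ on its Bass--Serre tree is not unimodular. It has no lift to a hyperbolic group with hyperbolic stabilizers.
\end{example}

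We end with the question left open by Theorem~\ref{thm:faithful} and Corollary~\ref{cor:maximal}: does some infinite hyperbolic group have a faithful primitive action whose point stabilizers are free of finite rank?

\begin{thebibliography}{99}

\bibitem{Agol} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{BK} H. Bass and R. Kulkarni, \emph{Uniform tree lattices}, J. Amer. Math. Soc. \textbf{3} (1990), 843--902.

\bibitem{Baumslag} G. Baumslag, \emph{On generalised free products}, Math. Z. \textbf{78} (1962), 423--438.

\bibitem{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. \textbf{35} (1992), 85--101.

\bibitem{BFH} M. Bestvina, M. Feighn and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. \textbf{7} (1997), 215--244.

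\bibitem{BM} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{92} (2000), 151--194.

\bibitem{GG} T. Gelander and Y. Glasner, \emph{Countable primitive groups}, Geom. Funct. Anal. \textbf{17} (2008), 1479--1523.

\bibitem{GM} P. Ghosh and M. Mj, \emph{Regluing graphs of free groups}, Algebr. Geom. Topol. \textbf{22} (2022), 1969--2006.

\bibitem{GSS} Y. Glasner, J. Souto and P. Storm, \emph{Finitely generated subgroups of lattices in $\PSL_2\C$}, Proc. Amer. Math. Soc. \textbf{138} (2010), 2667--2676.

\bibitem{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{LMM} N. Lazarovich, A. Margolis and M. Mj, \emph{Commensurated hyperbolic subgroups}, arXiv:2309.13644.

\bibitem{MS} G. A. Margulis and G. A. Soifer, \emph{Maximal subgroups of infinite index in finitely generated linear groups}, J. Algebra \textbf{69} (1981), 1--23.

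\bibitem{Min} H. Min, \emph{Hyperbolic graphs of surface groups}, Algebr. Geom. Topol. \textbf{11} (2011), 449--476.

\bibitem{Mosher} L. Mosher, \emph{A hyperbolic-by-hyperbolic hyperbolic group}, Proc. Amer. Math. Soc. \textbf{125} (1997), 3447--3455.

\bibitem{Rips} E. Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{Serre} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{SW} Y. Shalom and G. A. Willis, \emph{Commensurated subgroups of arithmetic groups, totally disconnected groups and adelic rigidity}, Geom. Funct. Anal. \textbf{23} (2013), 1631--1683.

\bibitem{Wise} D. T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. \textbf{14} (2004), 150--214.

\end{thebibliography}

\end{document}
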